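\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{lmodern}

\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\newcommand{\F}{\ensuremath{\mathbb{F}}}
\newcommand{\T}{\ensuremath{\mathbb{T}}}
\newcommand{\Ex}{\ensuremath{\mathbb{E}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title[Isomorphic rigidity for noncommutative $L^p$-spaces]{Isomorphic rigidity for noncommutative $L^p$-spaces of high rank lattices and crossed products}
\author{Claude}
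\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $p\neq 2$, the Banach space $L^p(M)$ can retain much of the algebraic structure of a $\mathrm{II}_1$ factor $M$. Let $2<p<\infty$, and suppose that $L^p(M)$ is isomorphic to a subspace of $L^p(N)$. Then every Cartan subalgebra of $M$, together with its equivalence relation, reappears in an amplification of $N$ or of $N^{\op}$. If $M$ is the crossed product by a free ergodic action of a free group, then $M$ itself embeds into such an amplification.

It follows that for every $p\in(1,\infty)$ different from $2$ and every $n\geq 3$, the noncommutative $L^p$-space of $\SL(n,\Z)$ is not isomorphic to that of the hyperfinite factor, of a free group or of a lattice of rank one. Moreover, the isomorphism class of $L^p(M)$ characterizes the hyperfinite factor among all factors with a Cartan subalgebra, and there is a continuum of $\mathrm{II}_1$ factors with pairwise non-isomorphic $L^p$-spaces.
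\end{abstract}

\maketitle

\section{Introduction}
This article is concerned with the information about a von Neumann algebra that survives in its noncommutative $L^p$-space, once this space is viewed as a mere Banach space. We establish one rigidity theorem and draw four consequences from it, the first of which is about $\SL(n,\Z)$.

All our von Neumann algebras have separable predual. We write $R$ for the hyperfinite $\mathrm{II}_1$ factor and $L(\Gamma)$ for the von Neumann algebra of a group $\Gamma$. For $p\neq 2$, a surjective isometry between noncommutative $L^p$-spaces comes from a Jordan isomorphism of the algebras \cite{yeadon,sherman}. Isomorphisms are far more flexible. Haagerup, Rosenthal and Sukochev \cite{HRS} showed that the infinite-dimensional injective semifinite algebras produce only thirteen isomorphism classes of $L^p$-spaces, and that all free group factors produce the same one.

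Outside the injective world, the main invariants have come from approximation properties. Lafforgue and de la Salle \cite{LdlS} proved that $L^p(L(\SL(3,\Z)))$ fails the completely bounded approximation property (CBAP) when $|\frac1p-\frac12|>\frac14$. De Laat and de la Salle \cite{dLdlS} obtained the same for $\SL(2d-1,\Z)$ when $|\frac1p-\frac12|>\frac1{2d}$. These results distinguish operator spaces rather than Banach spaces, and for each lattice they leave out an interval of exponents around $2$. That interval is connected with the Kakeya conjecture \cite{dlS}. The isomorphism problem for the lattice von Neumann algebras themselves, which motivated this line of work, is addressed in \cite{openai}, but an isomorphism of $L^p$-spaces has no multiplicative structure to which such results could be applied. We know of no result in the literature that separates two $\mathrm{II}_1$ factors by the Banach space $L^p(M)$ for $p$ close to $2$.

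Our first result covers all exponents $p\neq2$ in $(1,\infty)$, already for $n=3$.
\begin{thm}\label{thm=sl}
Let $n\geq 3$, and let $N$ be a finite von Neumann algebra with the Haagerup property or the weak-* CBAP. Then $L^p(L(\SL(n,\Z)))$ is not isomorphic to a subspace of $L^p(N)$ for $2<p<\infty$, and it is not isomorphic to a quotient of $L^p(N)$ for $1<p<2$.
\end{thm}
This applies to $N=R$, and to $N=L(\Lambda)$ whenever $\Lambda$ is a hyperbolic group \cite{ozawa} or a lattice in a connected simple Lie group of real rank one with finite center \cite{CH}. In particular, $\SL(2,\Z)$ and $\SL(3,\Z)$ have non-isomorphic $L^p$-spaces for every $p\in(1,\infty)\setminus\{2\}$.
\begin{rem}
The obstruction is not a failure of approximation in $L^p$. It already occurs for the subgroup $\Z^2\rtimes\F_2$, whose $L^p$-space has the CBAP and a completely bounded Schauder basis \cite{JR}.
\end{rem}

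We now state the rigidity theorem. Let $M$ be a $\mathrm{II}_1$ factor and $A\subset M$ a regular subalgebra, i.e., one whose normalizer generates $M$. We call $A\subset M$ \emph{admissible} if
\begin{itemize}
\item $A$ is maximal abelian (a Cartan subalgebra), or
\item $A$ is a hyperfinite subfactor of infinite index with trivial relative commutant.
\end{itemize}
Examples are $A\subset A\rtimes\Gamma$, where an infinite group $\Gamma$ acts freely, ergodically and preserving a probability measure on $A=L^\infty(X)$, or acts by outer automorphisms on $A=R$. An \emph{amplification} of a semifinite algebra $N$ is a corner $e(B(\ell^2)\vt N)e$, where $e$ is a nonzero projection of finite trace. It carries the normalized trace.
\begin{thm}\label{thm=main}
Let $A\subset M$ be admissible, and let $G$ be a countable subgroup of the normalizer of $A$ such that $A$ and $G$ generate $M$. Let $N$ be semifinite, let $2<p<\infty$, and suppose that $L^p(M)$ is isomorphic to a subspace of $L^p(N)$. Then there are an amplification $P$ of $N$ or of $N^{\op}$, a trace-preserving embedding $\theta\colon A\to P$ and unitaries $w_g\in P$ such that
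\[ w_g\,\theta(a)\,w_g^*=\theta(gag^*)\qquad(a\in A,\ g\in G).\]
\end{thm}
By duality, the conclusion also holds if $1<p<2$ and $L^p(M)$ is isomorphic to a quotient of $L^p(N)$. For actions of free groups, the theorem turns into an exact criterion.
\begin{thm}\label{thm=free}
Let $M$ be the crossed product of a free group $\F_k$, with $1\leq k\leq\infty$, by an action of one of the two kinds above.
\begin{enumerate}[(i)]
\item Let $N$ be semifinite and $2<p<\infty$. Then $L^p(M)$ is isomorphic to a subspace of $L^p(B(\ell^2)\vt N)$ if and only if $M$ embeds into an amplification of $N$ or of $N^{\op}$.
\item Let $M_1$ be a second such crossed product, suppose that $M\cong M\vt R$ and $M_1\cong M_1\vt R$, and let $p\in(1,\infty)\setminus\{2\}$. Then $L^p(M)$ and $L^p(M_1)$ are isomorphic if and only if each of $M$ and $M_1$ embeds into the other one or into its opposite.
\end{enumerate}
\end{thm}
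Two further consequences are that $L^p(M)$ detects amenability and that it takes as many isomorphism types as possible.
\begin{thm}\label{thm=cartan}
Let $M$ be a $\mathrm{II}_1$ factor with a Cartan subalgebra. Suppose that for some $2<p<\infty$, the space $L^p(M)$ is isomorphic to a subspace of $L^p(N)$, where $N$ is injective and semifinite or a free group factor. Then $M\cong R$. In particular, for $p\in(1,\infty)\setminus\{2\}$, the space $L^p(M)$ is isomorphic to $L^p(R)$ if and only if $M\cong R$.
\end{thm}
\begin{thm}\label{thm=continuum}
There is a continuum of $\mathrm{II}_1$ factors whose $L^p$-spaces are pairwise non-isomorphic for every $p\in(1,\infty)\setminus\{2\}$. For $2<p<\infty$, there is no $\mathrm{II}_1$ factor $N$ such that $L^p(N)$ contains isomorphic copies of all these spaces.
\end{thm}
Our method has two clear limits. It does not separate the groups $\SL(n,\Z)$ for different $n\geq3$. It also needs a diffuse amenable subalgebra with a non-amenable normalizer, and free group factors have none \cite{OP}. So we do not answer the following question.
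\begin{center}
\textbf{Question:} Is $L^p(L(\F_2))$ isomorphic to $L^p(R)$ for some $p\neq2$?
\end{center}

Here is the idea of the proof of Theorem \ref{thm=main}. By the noncommutative Khintchine inequality, an isomorphic embedding $T$ preserves square functions up to constants. An average of $T(wb)^*T(wb')$ over all unitaries $w\in M$ would be a completely positive function of $b^*b'$, but such an average is not available when $M$ is not amenable. We average over $A$ only, and we replace invariance under $G$ by stationarity for a random walk. This produces a bimodule with vectors $\xi(g)$ indexed by $G$. Testing against small projections of $A$ shows that these vectors have a common component in sub-bimodules of finite dimension. The main new point is that the densities of these components, on the space of isomorphism classes of such bimodules, form a submartingale along the random walk. Its convergence yields a finite invariant measure on that space, and hence a bimodule that is isomorphic to all its twists by $G$.

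Several ingredients are borrowed. The passage from an embedding to a positive operator through square functions, and the use of its atomic part, come from the commutative theory of Johnson, Maurey, Schechtman and Tzafriri \cite{JMST} and of Kalton \cite{kalton}. Cutting by fine partitions and extracting projections of finite trace are in the spirit of Popa's local quantization \cite{popa1} and intertwining \cite{popa2} techniques. Stationarity as a substitute for invariance is the principle behind Poisson boundaries; see \cite{DP} for $\mathrm{II}_1$ factors.

Section \ref{sec=prelim} collects preliminaries. The stationary square function is constructed in Section \ref{sec=square} and used in Section \ref{sec=rigidity} to prove Theorem \ref{thm=main}. The other four theorems are derived in Section \ref{sec=applications}, where we also note that linearity of the embedding is not needed.

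\section{Preliminaries}\label{sec=prelim}

\subsection{Noncommutative $L^p$-spaces}
We refer to \cite{PX} for the following facts. Let $N$ be a von Neumann algebra with a normal faithful semifinite trace $\tau$. For $1<r<\infty$, the space $L^r(N)$ is uniformly convex, and its dual is $L^{r'}(N)$ for the conjugate exponent $r'$. The linear map $x\mapsto x^{\op}$ is an isometry onto $L^r(N^{\op})$. If $\tau$ is semifinite on a subalgebra $N_0$, then $L^r(N_0)$ is a complemented subspace of $L^r(N)$.

Until the end of Section \ref{sec=rigidity}, we fix $2<p<\infty$ and put $q=\frac p2$. For a finite family $(x_j)$ in $L^p(N)$, we call $\sum x_j^*x_j$ its column sum and $\sum x_jx_j^*$ its row sum, and we write
\[ \|(x_j)\|_{\rc}=\max\Big\{\Big\|\sum x_j^*x_j\Big\|_q,\ \Big\|\sum x_jx_j^*\Big\|_q\Big\}.\]
The noncommutative Khintchine inequality \cite{LP,PX} states that for independent random signs $\varepsilon_j$,
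\begin{equation}\label{eq=khintchine}
\|(x_j)\|_{\rc}^q\leq\Ex\Big\|\sum\varepsilon_jx_j\Big\|_p^p\leq K_p\|(x_j)\|_{\rc}^q,
\end{equation}
where $K_p$ depends only on $p$. It extends to countable families with $\sum\|x_j\|_p^2<\infty$.

\subsection{Random walks}
Given an infinite countable group $G$, we fix a symmetric probability measure $\mu$ on $G$ with full support. Its $n$-th convolution power is denoted by $\mu_n$.
\begin{lemma}\label{lem=ergodic}
Let $\pi$ be an isometric representation of $G$ on a uniformly convex Banach space, and put $\pi(\mu)=\sum_s\mu(s)\pi(s)$. For every vector $x$, the sequence $\pi(\mu)^nx$ converges in norm to a $G$-invariant vector.
\end{lemma}
\begin{proof}
We have $\pi(\mu)=t+(1-t)V$ with $t=\mu(1)\in(0,1)$ and $\|V\|\leq1$. The binomial formula gives $\|\pi(\mu)^n(1-\pi(\mu))\|\to0$. By the mean ergodic theorem, the space is the sum of the kernel of $1-\pi(\mu)$ and the closure of its range. By strict convexity, the vectors in the kernel are $G$-invariant.
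\end{proof}

\subsection{Central parts}
Let $A$ be an abelian von Neumann algebra or $A=R$. Fix an increasing sequence of finite-dimensional unital subalgebras $A_k$ with weakly dense union, which are matrix algebras if $A=R$. We define a random partition of unity $(e_i)$ in $A_k$. In the abelian case it consists of the minimal projections of $A_k$. If $A_k$ is a matrix algebra, it is the conjugate of the diagonal matrix units by a Haar distributed unitary.

Let $A\to Q$ be a normal unital $*$-homomorphism into a semifinite algebra $(Q,\Tr)$. We omit it from the notation, and we do not assume that $\Tr$ is semifinite on $A$. For $Y\in L^r(Q)$, put
\[ \cE_kY=\int_{U(A_k)}vYv^*\,dv,\qquad \cD_kY=\sum_ie_iYe_i.\]
\begin{lemma}\label{lem=central}
Let $1<r<\infty$. There is a positive contractive projection $\cE$ of $L^r(Q)$ onto the elements commuting with $A$ such that $\|\cE_kY-\cE Y\|_r\to0$, and $\|\cD_kY-\cE Y\|_r\to0$ in probability, for all $Y\in L^r(Q)$. It is bimodular over $A'\cap Q$ and commutes with conjugation by the unitaries of $Q$ that normalize $A$.
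\end{lemma}
\begin{proof}
For $r=2$, the $\cE_k$ are orthogonal projections. By normality, they decrease to the orthogonal projection $\cE$ onto the elements commuting with $A$, and $\cE$ has the stated algebraic properties. In the abelian case $\cD_k=\cE_k$. If $A_k$ has size $d$ and matrix units $e_{ij}$, then
\[ \Ex\sum_ie_i\otimes e_i=\frac1{d+1}\Big(1+\sum_{i,j}e_{ij}\otimes e_{ji}\Big),\quad\textrm{so}\quad \Ex\,\cD_kY=\frac{Y+d\,\cE_kY}{d+1}.\]
As $\cD_k$ is an orthogonal projection dominating $\cE$, we get
\[ \Ex\|\cD_kY-\cE Y\|_2^2=\frac{\|Y\|_2^2+d\|\cE_kY\|_2^2}{d+1}-\|\cE Y\|_2^2\longrightarrow0.\]
The maps $\cE_k$ and $\cD_k$ are contractive on $L^r(Q)$ for all $1\leq r\leq\infty$. Hence, for $Y\in L^1(Q)\cap Q$, H\"older's inequality gives the convergence in $L^r(Q)$ for $1<r<\infty$. The general case follows by density.
\end{proof}

\subsection{Admissible inclusions}
Let $A\subset M$ and $G$ be as in Theorem \ref{thm=main}, and let $E_A$ be the trace-preserving conditional expectation onto $A$. Note that $A'\cap M\subset A$ and that $G$ is infinite.
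\begin{lemma}\label{lem=spread}
The numbers $\delta_n=\sum_{g,h\in G}\mu_n(g)\mu_n(h)\|E_A(gh^*)\|_2^2$ tend to $0$.
\end{lemma}
\begin{proof}
Consider the basic construction $\langle M,e_A\rangle=(JAJ)'$ with its canonical trace. Then $\delta_n$ is the square of the $L^2$-norm of $\sum_g\mu_n(g)g^*e_Ag$. By Lemma \ref{lem=ergodic}, these elements converge to an element of $L^2$ that commutes with $G$. It also commutes with $A$, so it is affiliated with $M'\cap\langle M,e_A\rangle=J(A'\cap M)J$. All nonzero projections of this algebra have infinite trace. For a subfactor this holds because the index is infinite, and for a Cartan subalgebra because the associated equivalence relation has infinite classes \cite{FM}. Hence the limit is $0$.
\end{proof}

\section{Stationary square functions}\label{sec=square}
In this section and the next one, we keep the assumptions of Theorem \ref{thm=main} and fix an isomorphic embedding $T\colon L^p(M)\to L^p(N)$. Put $\tN=N\oplus N^{\op}$, and define $r$ by $\frac1p+\frac1r=\frac12$. Sesquilinear maps are linear in the second variable.
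\begin{prop}\label{prop=form}
There are a constant $C$ and a bounded sesquilinear map $\Theta\colon L^p(M)\times L^p(M)\to L^q(\tN)$ such that for all $b,b',b_j\in L^p(M)$ and $y_j\in L^r(\tN)$:
\begin{enumerate}[(i)]
\item $\sum_{i,j}\tau(y_i^*\Theta(b_i,b_j)y_j)\geq0$;
\item $\Theta(vb,vb')=\Theta(b,b')$ for all $v\in U(A)$;
\item $\Theta(b,b')=\sum_{s\in G}\mu(s)\Theta(sb,sb')$;
\item $\|b\|_p^2\leq C\|\Theta(b,b)\|_q$;
\item $\|\sum_j\Theta(b_j,b_j)\|_q\leq C\|\sum_jb_j^*b_j\|_q$.
\end{enumerate}
\end{prop}
\begin{proof}
Define $S\colon L^p(M)\to L^p(\tN)$ by $S(x)=(Tx,(Tx)^{\op})$. The two components of $\sum S(x_j)^*S(x_j)$ are the column sum and the row sum of $(Tx_j)$. By \eqref{eq=khintchine}, applied in $L^p(M)$ and in $L^p(N)$, there is a constant $C$ such that
\begin{equation}\label{eq=rc}
C^{-1}\|(x_j)\|_{\rc}\leq\Big\|\sum_jS(x_j)^*S(x_j)\Big\|_q\leq C\|(x_j)\|_{\rc}
\end{equation}
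for all finite families.

For $w\in U(M)$, put $\Theta_w(b,b')=S(wb)^*S(wb')$. Let $\mathcal C$ be the closed convex hull of these maps for the topology of pointwise weak convergence. Since $L^q(\tN)$ is reflexive, $\mathcal C$ is compact. Its elements are sesquilinear, have norm at most $\|S\|^2$ and satisfy (i). By \eqref{eq=rc} and the weak lower semicontinuity of the norm, they also satisfy
\begin{equation}\label{eq=upper}
\Big\|\sum_j\Theta(b_j,b_j)\Big\|_q\leq C\|(b_j)\|_{\rc}.
\end{equation}
For a finite convex combination $\Theta=\sum c_k\Theta_{w_k}$, the first inequality of \eqref{eq=rc}, applied to the family $(c_k^{1/2}w_kb)_k$, gives (iv). The weak closure of the convex set formed by the corresponding elements $\Theta(b,b)$ equals its norm closure. Hence (iv) holds on all of $\mathcal C$.

The set $\mathcal C$ is stable under $\Theta\mapsto\Theta(u\,\cdot,u\,\cdot)$ for $u\in U(M)$. Average an element of $\mathcal C$ over $U(A_k)$ and take a cluster point as $k\to\infty$. The result is invariant under all $U(A_k)$. Their union is strongly dense in $U(A)$, and $v\mapsto vb$ is continuous from the strong topology to $L^p(M)$, so the result satisfies (ii). The elements of $\mathcal C$ satisfying (ii) thus form a nonempty compact convex set. Since $G$ normalizes $A$, this set is preserved by the continuous affine map $\Theta\mapsto\sum_s\mu(s)\Theta(s\,\cdot,s\,\cdot)$. Let $\Theta$ be a fixed point. It satisfies (i)--(iv).

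It remains to remove the row sum $y=\sum_jb_jb_j^*$ from \eqref{eq=upper}. By Lemma \ref{lem=central} for $Q=M$, there are convex combinations $y'=\sum c_kv_kyv_k^*$, with $v_k\in U(A)$, arbitrarily close to $\cE y$ in $L^q(M)$. By Lemma \ref{lem=ergodic}, the elements $\sum_g\mu_n(g)g(\cE y)g^*$ converge. The limit commutes with $A$ and $G$, so it equals $\tau(y)1$. By (ii) and (iii),
\[ \sum_j\Theta(b_j,b_j)=\sum_{j,k,g}c_k\mu_n(g)\,\Theta(gv_kb_j,gv_kb_j).\]
Apply \eqref{eq=upper} to the family $((c_k\mu_n(g))^{1/2}gv_kb_j)_{j,k,g}$. Its column sum is $\sum b_j^*b_j$. Its row sum is $\sum_g\mu_n(g)gy'g^*$, whose norm can be made arbitrarily close to $\tau(y)=\tau(\sum b_j^*b_j)\leq\|\sum b_j^*b_j\|_q$. This proves (v).
\end{proof}

Next we realize $\Theta$ as an inner product, by the usual construction for $L^p$-modules (see \cite{JS}). Given a projection $f\in B(\ell^2)\vt\tN$, write
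\[ Q=f(B(\ell^2)\vt\tN)f,\qquad \mathcal L=f(\ell^2\otimes L^2(\tN)).\]
Then $Q$ is the commutant of the right action of $\tN$ on $\mathcal L$. We denote its natural trace by $\Tr$. By a \emph{column} we mean an element of $fL^p(B(\ell^2)\vt\tN)(e_{11}\otimes1)$. If $\zeta$ and $\zeta'$ are columns, then $\zeta^*\zeta'\in L^q(\tN)$ and $\zeta'\zeta^*\in L^q(Q)$. A column $\zeta$ is determined by the vectors $\zeta y\in\mathcal L$ for $y\in L^r(\tN)$.
\begin{lemma}\label{lem=columns}
There are a projection $f$, a normal unital $*$-homomorphism $M\to Q$ and a bounded linear map $\xi$ from $L^p(M)$ to the columns, such that $A'\cap Q$ is properly infinite and
\[ \xi(b)^*\xi(b')=\Theta(b,b'),\qquad \xi(ab)=a\,\xi(b)\qquad(a\in A,\ b,b'\in L^p(M)).\]
\end{lemma}
\begin{proof}
By (i), the formula $\langle b\otimes y,b'\otimes y'\rangle=\tau(y^*\Theta(b,b')y')$ defines a positive semidefinite form on the algebraic tensor product $L^p(M)\otimes L^r(\tN)$. Let $\mathcal H$ be the associated Hilbert space, which is separable. The algebra $\tN$ acts on $\mathcal H$ from the right, and by (ii), $A$ acts from the left. The formula for the inner product shows that both actions are normal.

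Put $\mathcal L=\ell^2\otimes(L^2(M)\otimes_A\mathcal H)$. This is an $M$-$\tN$-bimodule containing $\mathcal H$ as an $A$-$\tN$-sub-bimodule. As a right module, it has the form $f(\ell^2\otimes L^2(\tN))$. This gives the homomorphism $M\to Q$, and the factor $\ell^2$ makes $A'\cap Q$ properly infinite.

For $b\in L^p(M)$, the assignment $\Theta(b,b)^{1/2}y\mapsto b\otimes y$ extends to a right $\tN$-linear partial isometry $V_b\colon L^2(\tN)\to\mathcal L$. The column $\xi(b)=V_b\Theta(b,b)^{1/2}$ satisfies $\xi(b)y=b\otimes y$ for all $y\in L^r(\tN)$. All assertions about $\xi$ follow from this identity.
\end{proof}
Although $M$ acts on the columns, the map $\xi$ is only $A$-linear. In general $\xi(g)\neq g\,\xi(1)$ for $g\in G$.

\section{Proof of the rigidity theorem}\label{sec=rigidity}

\subsection{Concentration on small projections}
For $n\geq1$, put
\[ Y_n=\sum_{g\in G}\mu_n(g)\,\xi(g)\xi(g)^*\in L^q(Q).\]
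\begin{lemma}\label{lem=concentration}
We have $\liminf_n\|\cE Y_n\|_q>0$.
\end{lemma}
\begin{proof}
For a projection $e\in A$, consider the random element
\[ b=\sum_g\varepsilon_g\,\mu_n(g)^{1/2}\,eg\in L^p(M).\]
The underlying family has row sum $e$ and column sum $y(e)=\sum_g\mu_n(g)g^*eg$. Its image under $\xi$ has row sum $eY_ne$ and column sum $\sum_g\mu_n(g)\Theta(eg,eg)$. Using \eqref{eq=khintchine} and Proposition \ref{prop=form}(iv) and (v), we obtain
\[ \tau(e)\leq\Ex\|b\|_p^p\leq C^q\,\Ex\|\xi(b)\|_p^p\leq C_1\big(\|eY_ne\|_q^q+\|y(e)\|_q^q\big),\]
with $C_1$ independent of $n$ and $e$. Summing over the random partition $(e_i)$ of $A_k$ gives
\begin{equation}\label{eq=partition}
1\leq C_1\Big(\|\cD_kY_n\|_q^q+\sum_i\|y(e_i)\|_q^q\Big).
\end{equation}

We have $0\leq y(e_i)\leq1$ and $\sum_i\tau(y(e_i))=1$. With $\gamma=\min\{1,q-1\}$, H\"older's inequality gives $\sum_i\|y(e_i)\|_q^q\leq(\sum_i\|y(e_i)\|_2^2)^\gamma$. Moreover,
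\[ \sum_i\|y(e_i)\|_2^2=\sum_{g,h}\mu_n(g)\mu_n(h)\sum_i\|e_igh^*e_i\|_2^2=\sum_{g,h}\mu_n(g)\mu_n(h)\|\cD_k(gh^*)\|_2^2.\]
We let $k\to\infty$ and apply Lemma \ref{lem=central}, both in $Q$ and in $M$. On $M$, the map $\cE$ is the conditional expectation onto $A'\cap M\subset A$. So the last sum converges in probability to a number that is at most $\delta_n$. Thus \eqref{eq=partition} yields $1\leq C_1(\|\cE Y_n\|_q^q+\delta_n^\gamma)$, and we conclude by Lemma \ref{lem=spread}.
\end{proof}

\subsection{Densities on the center}
Let $z_0$ be the supremum of the projections of $A'\cap Q$ with finite trace. It is central in $A'\cap Q$ and commutes with $G$. Put $B=(A'\cap Q)z_0$. The trace $\Tr$ is semifinite on $B$, and $G$ acts on $B$ by trace-preserving automorphisms.

If $Y\in L^q(Q)$ is positive and commutes with $A$, then its spectral projections $1_{(t,\infty)}(Y)$, for $t>0$, lie in $A'\cap Q$ and have finite trace. Hence $Y\in L^q(B)$. In particular, $B\neq0$ by Lemma \ref{lem=concentration}.

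Write the center of $B$ as $Z=L^\infty(\Omega,\nu)$, with $\nu$ a probability measure. The action of $G$ on $Z$ is nonsingular, so it induces a positive isometric representation $\pi$ on $L^q(\Omega,\nu)$ in the usual way. For positive $Y\in L^q(B)$, define a nonnegative function $\rho(Y)\in L^q(\Omega,\nu)$ by
\[ \int z\,\rho(Y)^q\,d\nu=\Tr(zY^q)\qquad(z\in Z).\]
The map $\rho$ is positively homogeneous. For projections $z\in Z$ and for $g\in G$,
\begin{equation}\label{eq=rho}
\|z\rho(Y)\|_q=\|zY\|_q,\qquad \rho(gYg^*)=\pi(g)\rho(Y).
\end{equation}
\begin{lemma}\label{lem=density}
\begin{enumerate}[(a)]
\item If $Y=\sum_sY_s$ is a norm convergent series of positive elements of $L^q(B)$, then $\rho(Y)\leq\sum_s\rho(Y_s)$ almost everywhere.
\item Let $\zeta$ and $\zeta_s$ be columns such that $\zeta^*a\zeta=\sum_s\zeta_s^*a\zeta_s$ in $L^q(\tN)$ for all $a\in A$. Then $\rho(\cE(\zeta\zeta^*))\leq\sum_s\rho(\cE(\zeta_s\zeta_s^*))$ almost everywhere.
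\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that the inequality fails for a sum of two terms. Then there are numbers $\alpha,\beta\geq0$ and a non-null set on which $\rho(Y_1)\leq\alpha$, $\rho(Y_2)\leq\beta$ and $\rho(Y_1+Y_2)>\alpha+\beta$. If $z$ is its indicator function, \eqref{eq=rho} gives $\|z(Y_1+Y_2)\|_q>\|zY_1\|_q+\|zY_2\|_q$, which is absurd. The inequality for finite sums follows. For a series, note that the image under $\rho$ of its tail tends to $0$ in norm, and hence almost everywhere along a subsequence.

(b) Let $\mathcal K\subset\mathcal L$ be the closed span of the vectors $a\zeta y$, with $a\in A$ and $y\in L^r(\tN)$. By assumption, $a\zeta y\mapsto(a\zeta_sy)_s$ extends to an isometry of $A$-$\tN$-bimodules from $\mathcal K$ to $\bigoplus_s\mathcal L$. Extend its components by $0$ on $\mathcal K^\perp$. We obtain elements $x_s\in A'\cap Q$ such that $x_s\zeta=\zeta_s$ and such that $\sum_sx_s^*x_s$ is the projection $e_{\mathcal K}$ onto $\mathcal K$.

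Put $Y=\cE(\zeta\zeta^*)$. By bimodularity, $e_{\mathcal K}Y=Y$ and $x_sYx_s^*=\cE(\zeta_s\zeta_s^*)$. Hence $Y=\sum_sY^{1/2}x_s^*x_sY^{1/2}$, with convergence in norm. Since $x_sY^{1/2}$ commutes with $Z$, the trace property gives $\rho(Y^{1/2}x_s^*x_sY^{1/2})=\rho(x_sYx_s^*)$. Now apply (a).
\end{proof}

\subsection{An invariant measure}
\begin{prop}\label{prop=invariant}
There is a nonzero $G$-invariant normal positive functional on $Z$.
\end{prop}
\begin{proof}
For $g\in G$, consider the column $\zeta_g=g^*\xi(g)$ and the function
\[ h_g=\rho(\cE(\zeta_g\zeta_g^*)).\]
We have $\|h_g\|_q\leq\|\Theta(g,g)\|_q\leq C$. For $a\in A$, the element $gag^*$ lies in $A$, so
\[ \zeta_g^*a\zeta_g=\xi(g)^*(gag^*)\xi(g)=\xi(g)^*\xi(ga)=\Theta(g,ga).\]
Proposition \ref{prop=form}(iii) therefore says that $\zeta_g^*a\zeta_g=\sum_s\mu(s)\zeta_{sg}^*a\zeta_{sg}$. By Lemma \ref{lem=density}(b),
\begin{equation}\label{eq=subharmonic}
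h_g\leq\sum_s\mu(s)h_{sg}.
\end{equation}

Let $s_1,s_2,\dots$ be independent with law $\mu$, and put $g_n=s_n\cdots s_1$. By \eqref{eq=subharmonic}, the sequence $(h_{g_n})_n$ is a nonnegative submartingale on the product of $\Omega$ with the space of paths. It is bounded in $L^q$, and $q>1$. By Doob's theorem it converges in $L^q$. Hence
\[ \eta_l=\sup_{n\geq l}\Ex\|h_{g_n}-h_{g_l}\|_q\longrightarrow0\qquad(l\to\infty).\]

On the other hand, $\cE Y_n=\sum_g\mu_n(g)\,g\,\cE(\zeta_g\zeta_g^*)\,g^*$. By Lemma \ref{lem=density}(a) and \eqref{eq=rho}, we get for $n\geq l$ that
\[ \|\cE Y_n\|_q\leq\big\|\Ex\,\pi(g_n)h_{g_n}\big\|_q\leq\big\|\Ex\,\pi(g_n)h_{g_l}\big\|_q+\eta_l=\big\|\pi(\mu)^{n-l}\,\Ex\,\pi(g_l)h_{g_l}\big\|_q+\eta_l.\]
By Lemma \ref{lem=concentration}, we can fix $l$ with $\eta_l<\liminf_n\|\cE Y_n\|_q$. By Lemma \ref{lem=ergodic}, the functions $\pi(\mu)^{n-l}\,\Ex\,\pi(g_l)h_{g_l}$ converge as $n\to\infty$ to an invariant function $h\geq0$, and the inequality above shows that $h\neq0$. The functional $z\mapsto\int zh^q\,d\nu$ is as required.
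\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=main}]
Let $m$ be the functional from Proposition \ref{prop=invariant}. We first find a nonzero projection $e\in B$ of finite trace such that the functional $z\mapsto\Tr(ze)$ on $Z$ is $G$-invariant. The algebra $B$ is semifinite and properly infinite, and its parts of type $\mathrm{I}$ and type $\mathrm{II}$ are $G$-invariant. So we may assume that $m$ is supported on one of them.

In an algebra of type $\mathrm{II}_\infty$, the center-valued dimension takes all nonnegative values. In this case there is thus a projection $e$ with $\Tr(ze)=m(z)$ for all $z\in Z$.

In the type $\mathrm{I}$ part, let $e_0$ be an abelian projection with full central support. Any two such projections are equivalent. Hence $m_0(z)=\Tr(ze_0)$ is a $G$-invariant normal faithful semifinite weight on the center of this part. The density of $m$ with respect to $m_0$ is $G$-invariant and integrable. For small $t>0$, the set where it exceeds $t$ defines a nonzero invariant central projection $z_1$ with $m_0(z_1)<\infty$. Take $e=z_1e_0$.

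For $g\in G$, the projections $e$ and $geg^*$ of $B$ have finite trace and satisfy $\Tr(ze)=\Tr(zgeg^*)$ for all $z\in Z$. By the comparison theorem, there is $x_g\in B$ with $x_g^*x_g=geg^*$ and $x_gx_g^*=e$. Put
\[ P=eQe,\qquad \theta(a)=ae,\qquad w_g=x_gge.\]
Then $w_g$ is a unitary of $P$. Since $x_g$ and $e$ commute with $A$, we have $w_g\theta(a)w_g^*=\theta(gag^*)$.

The algebra $P$ is an amplification of $N\oplus N^{\op}$. After cutting by the unit of a summand that does not annihilate $e$, it is an amplification of $N$ or of $N^{\op}$. Finally, the composition of $\theta$ with the trace of $P$ is a $G$-invariant normal tracial state on $A$. As $M$ is a factor, $G$ acts ergodically on the center of $A$, so this state is $\tau$.
\end{proof}

\section{Non-embeddability of noncommutative $L^p$-spaces}\label{sec=applications}

\subsection{Crossed products by free groups}
\begin{proof}[Proof of Theorem \ref{thm=free}]
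(i) Write $M=A\rtimes\F_k$, with canonical unitaries $u_g$. Suppose that $L^p(M)$ is isomorphic to a subspace of $L^p(B(\ell^2)\vt N)$. Theorem \ref{thm=main} gives an amplification $P$ of $N$ or $N^{\op}$, an embedding $\theta\colon A\to P$ and unitaries implementing the action. Keep those that correspond to the free generators, and extend them to a representation $g\mapsto w_g$ of $\F_k$. Then $au_g\mapsto\theta(a)w_g$ is a $*$-homomorphism on the algebraic crossed product.

For $g\neq1$, the element $x=\theta^{-1}(E_{\theta(A)}(w_g))$ of $A$ satisfies $xa=(u_gau_g^*)x$ for all $a\in A$. Since the action is free or outer, $x=0$. So the homomorphism preserves the trace, and it extends to an embedding $M\to P$.

Conversely, an embedding of the factor $M$ into an amplification preserves the trace. It therefore induces an isomorphic embedding of the $L^p$-spaces.

(ii) Suppose that the two spaces are isomorphic. By duality we may assume that $p>2$. Every amplification of a factor that absorbs $R$ is isomorphic to this factor, so (i) gives the two embeddings.

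Conversely, given the embeddings, each of $X=L^p(M)$ and $X_1=L^p(M_1)$ is isomorphic to a complemented subspace of the other. Since $M\cong M\vt R$ contains $M\vt\ell^\infty$, the space $X$ contains a complemented copy of $\ell^p(X)$, and hence $X\cong\ell^p(X)$. The same holds for $X_1$. Pe\l czy\'nski's decomposition method gives $X\cong X\oplus X_1\cong X_1$.
\end{proof}

\subsection{The groups $\SL(n,\Z)$}
From now on, $\F_2$ denotes a free subgroup of finite index in $\SL(2,\Z)$.
\begin{proof}[Proof of Theorem \ref{thm=sl}]
By duality we may assume that $p>2$. The group $\Lambda=\Z^2\rtimes\F_2$ is a subgroup of $\SL(n,\Z)$. Its von Neumann algebra is $L^\infty(\T^2)\rtimes\F_2$, where the action is free and ergodic. If $L^p(L(\SL(n,\Z)))$ were isomorphic to a subspace of $L^p(N)$, then so would be $L^p(L(\Lambda))$. By Theorem \ref{thm=free}, the factor $L(\Lambda)$ would embed into an amplification of $N$ or $N^{\op}$. After cutting by a central projection, it would embed into a corner of $M_d(N)$ or $M_d(N^{\op})$ for some $d$.

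For finite von Neumann algebras, the Haagerup property and the weak-* CBAP pass to matrix algebras, corners, opposite algebras and subalgebras. For $L(\Lambda)$, they are equivalent to the Haagerup property and to weak amenability of $\Lambda$, respectively (see \cite{jolissaint} and \cite[Chapter 12]{BO}). But $\Lambda$ does not have the Haagerup property, because the pair $(\Lambda,\Z^2)$ has relative property (T). It is not weakly amenable either, because it has finite index in $\Z^2\rtimes\SL(2,\Z)$, which is not weakly amenable by a theorem of Haagerup \cite{haagerup}.
\end{proof}

\subsection{Factors with a Cartan subalgebra}
\begin{proof}[Proof of Theorem \ref{thm=cartan}]
Let $A=L^\infty(X)$ be the Cartan subalgebra, and choose $G$ as in Theorem \ref{thm=main}. The associated equivalence relation $\mathcal R$ is the orbit relation of $G$ on $X$ \cite{FM}. By the theorem of Connes, Feldman and Weiss \cite{CFW}, it suffices to show that $\mathcal R$ is amenable. This means that there is a conditional expectation from $L^\infty(\mathcal R)$ onto the functions of the first variable that is equivariant for the action of $G$ on the first variable.

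Take $P$, $\theta$ and $w_g$ from Theorem \ref{thm=main}, and let $P_0\subset P$ be generated by $\theta(A)$ and the $w_g$. We claim that $P_0$ is injective. This is clear if $N$ is injective. If $N$ is a free group factor, then $P$ is an interpolated free group factor and embeds into $L(\F_2)$ \cite{dykema}. The claim then follows from the theorem of Ozawa and Popa \cite{OP} that the normalizer of a diffuse amenable subalgebra of $L(\F_2)$ generates an amenable algebra.

Consider the left and right actions of $\theta(A)$ on $L^2(P_0)$. This bimodule is generated by the words $w$ in the unitaries $w_g$ and their adjoints. Each such word implements an element $g\in G$, and
\[ \tau(w^*\theta(a)w\theta(a'))=\tau(a\,ga'g^*)\qquad(a,a'\in A).\]
So the joint spectral measure of the vector $w$ is the measure of $X$ transported to the graph of $g$. Therefore the two actions extend to a normal unital $*$-homomorphism $\sigma\colon L^\infty(\mathcal R)\to B(L^2(P_0))$. Conjugation by $w_g$ corresponds under $\sigma$ to the action of $g$ on the first variable. Let $\Phi\colon B(L^2(P_0))\to P_0$ be a conditional expectation. Then $\theta^{-1}\circ E_{\theta(A)}\circ\Phi\circ\sigma$ is the required equivariant conditional expectation.

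The last assertion of the theorem follows by duality.
\end{proof}

\subsection{A continuum of isomorphism classes}
For irrational $\alpha\in(0,1)$, let $M_\alpha$ be the von Neumann algebra of $\Z^2\rtimes\F_2$ twisted by the cocycle
\[ ((v,g),(v',g'))\longmapsto\exp(\pi i\alpha\det(v,gv')).\]
We use the following theorem of Nicoara, Popa and Sasyk \cite{NPS}: a $\mathrm{II}_1$ factor with separable predual contains $M_\alpha$ for at most countably many $\alpha$.
\begin{proof}[Proof of Theorem \ref{thm=continuum}]
The subgroup $\Z^2$ generates a copy of $R$ in $M_\alpha$, and $M_\alpha=R\rtimes\F_2$. For $g\neq1$, all orbits of the conjugation action of $\Z^2$ on the coset $\Z^2g$ are infinite. Hence the action on $R$ is outer, and Theorem \ref{thm=free} applies to $M_\alpha$.

Let $N$ be a $\mathrm{II}_1$ factor. The fundamental group of $R$ consists of all positive reals, so every amplification of $N$ or $N^{\op}$ embeds into $N\vt N^{\op}\vt R$. It follows that there are only countably many $\alpha$ such that $L^p(M_\alpha)$ is isomorphic to a subspace of $L^p(N)$ for some $2<p<\infty$.

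Consider the equivalence relation on the parameters generated by the pairs $(\alpha,\beta)$ for which $L^p(M_\alpha)\cong L^p(M_\beta)$ for some $p\in(1,\infty)\setminus\{2\}$. By the previous paragraph and duality, its classes are countable. A set of representatives has the cardinality of the continuum and satisfies both assertions.
\end{proof}

\begin{rem}
For $2<p<\infty$, the isomorphic embedding in Theorem \ref{thm=main} can be replaced by a bi-Lipschitz one, and hence the same holds in its consequences. Indeed, a bi-Lipschitz map from the separable space $L^p(M)$ into the reflexive space $L^p(N)$ has a point of G\^ateaux differentiability \cite[Chapters 6 and 7]{BL}. The derivative $T$ at such a point is a real-linear isomorphic embedding. Then
\[ x\longmapsto\big(Tx-iT(ix),\ (Tx+iT(ix))^*\big)\]
is a complex-linear isomorphic embedding into $L^p(N\oplus N)$. Apply Theorem \ref{thm=main} and cut by the unit of one summand.
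\end{rem}

\begin{thebibliography}{99}

\bibitem{BL} Y.~Benyamini and J.~Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol.~1}, Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{CFW} A.~Connes, J.~Feldman and B.~Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981), 431--450.

\bibitem{CH} M.~Cowling and U.~Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. 96 (1989), 507--549.

\bibitem{DP} S.~Das and J.~Peterson, \emph{Poisson boundaries of $\mathrm{II}_1$ factors}, Compos. Math. 158 (2022), 1746--1776.

\bibitem{dykema} K.~Dykema, \emph{Interpolated free group factors}, Pacific J. Math. 163 (1994), 123--135.

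\bibitem{FM} J.~Feldman and C.~C.~Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras II}, Trans. Amer. Math. Soc. 234 (1977), 325--359.

\bibitem{haagerup} U.~Haagerup, \emph{Group $C^*$-algebras without the completely bounded approximation property}, J. Lie Theory 26 (2016), 861--887.

\bibitem{HRS} U.~Haagerup, H.~P.~Rosenthal and F.~A.~Sukochev, \emph{Banach embedding properties of non-commutative $L^p$-spaces}, Mem. Amer. Math. Soc. 163 (2003), no.~776.

\bibitem{JMST} W.~B.~Johnson, B.~Maurey, G.~Schechtman and L.~Tzafriri, \emph{Symmetric structures in Banach spaces}, Mem. Amer. Math. Soc. 19 (1979), no.~217.

\bibitem{jolissaint} P.~Jolissaint, \emph{Haagerup approximation property for finite von Neumann algebras}, J. Operator Theory 48 (2002), 549--571.

\bibitem{JR} M.~Junge and Z.-J.~Ruan, \emph{Approximation properties for noncommutative $L_p$-spaces associated with discrete groups}, Duke Math. J. 117 (2003), 313--341.

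\bibitem{JS} M.~Junge and D.~Sherman, \emph{Noncommutative $L^p$ modules}, J. Operator Theory 53 (2005), 3--34.

\bibitem{kalton} N.~J.~Kalton, \emph{The endomorphisms of $L_p$ $(0\leq p\leq1)$}, Indiana Univ. Math. J. 27 (1978), 353--381.

\bibitem{dLdlS} T.~de Laat and M.~de la Salle, \emph{Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders}, J. Reine Angew. Math. 737 (2018), 49--69.

\bibitem{LdlS} V.~Lafforgue and M.~de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011), 71--116.

\bibitem{LP} F.~Lust-Piquard and G.~Pisier, \emph{Noncommutative Khintchine and Paley inequalities}, Ark. Mat. 29 (1991), 241--260.

\bibitem{NPS} R.~Nicoara, S.~Popa and R.~Sasyk, \emph{On $\mathrm{II}_1$ factors arising from $2$-cocycles of $w$-rigid groups}, J. Funct. Anal. 242 (2007), 230--246.

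\bibitem{openai} OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint (2026), github.com/openai/math.

\bibitem{ozawa} N.~Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008), 271--280.

\bibitem{OP} N.~Ozawa and S.~Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. (2) 172 (2010), 713--749.

\bibitem{PX} G.~Pisier and Q.~Xu, \emph{Non-commutative $L^p$-spaces}, in: Handbook of the geometry of Banach spaces, Vol.~2, North-Holland, 2003, 1459--1517.

\bibitem{popa1} S.~Popa, \emph{Classification of amenable subfactors of type II}, Acta Math. 172 (1994), 163--255.

\bibitem{popa2} S.~Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups I}, Invent. Math. 165 (2006), 369--408.

\bibitem{dlS} M.~de la Salle, \emph{Kakeya conjecture and high-rank lattice von Neumann algebras}, preprint (2026), arXiv:2602.14623.

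\bibitem{sherman} D.~Sherman, \emph{Noncommutative $L^p$ structure encodes exactly Jordan structure}, J. Funct. Anal. 221 (2005), 150--166.

\bibitem{yeadon} F.~J.~Yeadon, \emph{Isometries of non-commutative $L^p$-spaces}, Math. Proc. Cambridge Philos. Soc. 90 (1981), 41--50.

\end{thebibliography}

\end{document}
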